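\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\M{\mathbf M}
\def\cI{\mathcal I}
\def\cR{\mathcal R}
\def\cM{\mathcal M}
\def\cD{\mathcal D}
\def\eps{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\one}{\mathbf 1}

\title{Integral currents of finite codimension in Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28C20, 49Q15, 49Q20, 60E15}
\keywords{Measures in Hilbert spaces, bounded variation functions, integral currents, Plateau problem, Gaussian isoperimetric inequality.}

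\begin{document}

\begin{abstract}
We extend the theory of sets with finite perimeter in a Hilbert space with a probability measure to oriented surfaces of any finite codimension. We solve the Plateau problem, although the Federer--Fleming compactness theorem fails, and we prove the sharp Gaussian isoperimetric inequality in every codimension. Both results apply to Gaussian measures and to invariant measures of some stochastic PDEs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with oriented surfaces of finite codimension in an infinite dimensional separable real Hilbert space $X$ carrying a probability measure $\nu$. In codimension one, the closed surfaces are boundaries of sets with finite perimeter. Their theory began with Fukushima and Hino \cite{Fu,FH}, was developed for Gaussian measures in \cite{AMMP,Hi,AMP,AF}, and was extended to Fomin differentiable measures by Da Prato and Lunardi \cite{DPL}. In $\R^n$, such sets are the first layer of the theory of integral currents \cite{FF}, which answers two questions in any codimension: is there a surface of least area with a given boundary, and how large can that area be? Here we answer these questions in $X$.

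We fix an orthonormal basis $\{e_i:\,i\in\N\}$ of $X$ and numbers $\lambda_i>0$ with $\sum_i\lambda_i<\infty$. We set $Re_i:=\lambda_i^{1/2}e_i$ and $\xi_i(x):=\lambda_i^{-1/2}\langle x,e_i\rangle$. A \emph{weight} is a continuous function $w:X\to(0,\infty)$ with positive infimum on each ball.

\begin{Hypothesis}\label{H1}
$\nu=w\nu_0$, where $w$ is a weight. Under $\nu_0$ the coordinates $\xi_i$ are independent with common density $\rho=e^{-W}$, where $W\in C^1(\R)$ is convex and $|W'(s)|\to\infty$ as $|s|\to\infty$.
\end{Hypothesis}

This covers the Gaussian, reaction--diffusion and product examples of \cite{DPL}. As in that paper, derivatives are taken along $R(X)$, which for Gaussian $\nu_0$ is the Cameron--Martin space.

A function has bounded variation when its gradient is a vector measure. In the same way, a current of codimension $k$ is a $k$-form $S$ whose coefficients are measures, and its boundary is the exterior derivative $dS$, defined through integration by parts. We call $S$ \emph{integral}, and write $S\in\cI_k(X)$, if $dS$ exists and almost all finite dimensional coordinate sections of $S$ are integer rectifiable. The \emph{mass} $\M(S)=\int_Xw\,d|S|$ is the area of $S$ with respect to $\nu$. The elements of $\cI_0(X)$ are the integer valued functions with locally bounded variation, and $\M(d\one_E)$ is the perimeter of $E$. If $\nu_0$ is Gaussian, $|S|$ is the Hausdorff--Gauss measure of codimension $k$ restricted to a Borel set, with integer multiplicity (Proposition \ref{haus}).

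Our first result solves the Plateau problem.

\begin{Theorem}\label{Plateau}
Let Hypothesis \ref{H1} hold, let $k\ge0$, and let $S_0\in\cI_k(X)$ satisfy $\M(S_0)+\M(dS_0)<\infty$. Then $\M$ attains its minimum on $\{S\in\cI_k(X):\,dS=dS_0\}$.
\end{Theorem}

The direct method does not apply. For $w=1$, the half-flats $\{\xi_1=\dots=\xi_k=0,\ \xi_j>0\}$, $j>k$, have mass and boundary mass independent of $j$. They converge weakly to a flat with multiplicity strictly between $0$ and $1$, so both the closure and the compactness theorem of Federer and Fleming fail. In problems for sets this difficulty is handled by convex relaxation and the coarea formula \cite{CMN,GN}. That tool is missing in higher codimension, where least mass with real and with integer coefficients may differ.

We proceed as follows. The norm of a form is of $\ell^2$ type, so a current with bounded mass cannot vary much in each of many disjoint blocks of coordinates. Along a minimizing sequence there is therefore a long gap, separating the coordinates that survive in the limit from those that escape. We freeze the latter at suitable values. On average this does not increase the mass, and its effect on the boundary disappears in the limit. The new sequence is compact, because its sections, tested against smooth forms, are $BV$ functions of the remaining variables with uniformly small tails.

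For the second result we need convexity.

\begin{Hypothesis}\label{H2}
$\nu_0=\gamma$ is Gaussian, that is, $\rho$ is the standard normal density. Moreover $w=e^{-2U}$, where $U\in C^1(X)$ is convex and bounded from below, and $\|\nabla U\|$ has at most polynomial growth.
\end{Hypothesis}

We set $\Psi(r):=(2\pi)^{-1/2}\int_r^\infty e^{-s^2/2}ds$.

\begin{Theorem}\label{Iso}
Let Hypothesis \ref{H2} hold, let $k\ge1$, and let $T\in\cI_k(X)$ satisfy $dT=0$.
\begin{itemize}
\item[(a)] If $\M(T)=(2\pi)^{-k/2}e^{-r^2/2}$ with $r>0$, there is $S\in\cI_{k-1}(X)$ such that
$$dS=T,\qquad \M(S)\le(2\pi)^{-(k-1)/2}\,\Psi(r).$$
\item[(b)] If $\nu=\gamma$ and $\M(T)<\infty$, there is $S\in\cI_{k-1}(X)$ such that
$$dS=T,\qquad \M(S)\le\sqrt{\pi/2}\;\M(T).$$
\end{itemize}
For $\nu=\gamma$, affine coordinate subspaces of codimension $k$ show that the bound in {\rm(a)} is optimal for every $r$ and that the constant in {\rm(b)} is optimal.
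\end{Theorem}

Thus, among closed surfaces of codimension $k$ with given Gaussian area below $(2\pi)^{-k/2}$, the flat ones are the hardest to fill. For $k=1$, (a) is the isoperimetric inequality of Borell \cite{Bo} and Sudakov and Tsirelson \cite{ST}, extended to convex weights by Bakry and Ledoux \cite{BL}. For $k\ge2$ we know of no earlier proof of (a), even in $\R^n$. In $\R^n$ we also show that only affine subspaces can give equality (Theorem \ref{finite}).

The scheme of the proof of (a) is due to Almgren \cite{Al}, who treated the Euclidean case: an extremal cycle has bounded mean curvature, and a cycle with bounded mean curvature cannot be too small. Filling inequalities in spheres, of which the Gaussian ones are the natural limit, are discussed by Gromov \cite{Gr}. We replace extremal cycles by the almost extremal ones given by Ekeland's principle, a device used for currents in \cite{AK}. The required lower bound on the area is, for smooth compact submanifolds and Gaussian weight, a case of Brendle's logarithmic Sobolev inequality \cite{Br}. Our cycles are not smooth, and in the Appendix we prove the bound for them by optimal transport, adapting ideas of \cite{Co,BE}. Statement (b) comes from an average of cones, as in \cite{Gr}, built with the rotation of Maurey and Pisier \cite{Pi}. The passage to infinite dimension relies on the argument that gives Theorem \ref{Plateau}.

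Surface measures of finite codimension in Wiener spaces go back to \cite{AM,FP}, and differential forms with Stokes and Hodge theorems in infinite dimension to \cite{Sm,Sh}. The Plateau problem in infinite dimensional spaces is solved in \cite{AK,AS} for surfaces of finite \emph{dimension}. To our knowledge, there was no existence theory for surfaces of infinite dimension and codimension at least two. The idea that slices of a current are $BV$ functions of the parameter comes from \cite{JS,AK}.

We do not study the regularity of minimizers, the equality cases in infinite dimension, or differentiable measures outside Hypothesis \ref{H1}.

\section{Notation and preliminaries}

Hypothesis \ref{H1} is assumed from now on.

\subsection{General notation}
$B_q$ is the closed ball of $X$ with center $0$ and radius $q$. $P_n$ is the orthogonal projection on the span of $e_1,\dots,e_n$, and $Y_n$ is its kernel. We write $x=(z,y)$, with $z=(\xi_1(x),\dots,\xi_n(x))\in\R^n$ and $y=x-P_nx\in Y_n$. Then
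$$\nu_0(dx)=\rho_n(z)\,dz\,\eta_n(dy),\qquad \rho_n(z):=\rho(z_1)\cdots\rho(z_n),$$
where $\eta_n$ is a probability measure on $Y_n$ and $\int\|y\|^2d\eta_n\to0$. $E_n$ is the conditional expectation given $\xi_1,\dots,\xi_n$, with respect to $\nu_0$.

$C^1_{bs}(X)$ is the space of bounded $C^1$ functions with bounded gradient and bounded support. We set
$$\partial_i\varphi:=\langle R\nabla\varphi,e_i\rangle=\frac{\partial\varphi}{\partial\xi_i},\qquad \partial_i^*\varphi:=\partial_i\varphi-W'(\xi_i)\varphi .$$

For weights, $w_j\to w$ means that $\inf_j\inf_{B_q}w_j>0$ for each $q$, and that $w_j(x_j)\to w(x)$ whenever $x_j\to x$. The convergence is then uniform on compact sets.

\subsection{Currents in $\R^n$}
A current of dimension $n-k$ with locally finite mass acts on test forms as $\phi\mapsto\int\omega\wedge\phi$, for a unique $k$-form $\omega=\sum_I\omega_Idz^I$ whose coefficients are Radon measures. We identify the current with $\omega$. Its boundary is, up to sign, the distributional derivative $d\omega$.

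$\cR_k(\R^n)$ is the group of locally integer rectifiable currents of codimension $k$; it is $\{0\}$ if $k>n$. For $\omega$ in this group, the total variation $|\omega|$ equals $\theta\,\mathcal H^{n-k}$ on a rectifiable set, with integer $\theta\ge1$. We denote by $\Pi(z)$ and $\Pi^\perp(z)$ the orthogonal projections on the approximate tangent and normal spaces. We write $\omega\in\cI_k(\R^n)$ if in addition $d\omega\in\cR_{k+1}(\R^n)$. We use the following classical facts.

\begin{itemize}
\item[(F1)] A sequence in $\cI_k(\R^n)$ with $|\omega_j|+|d\omega_j|$ locally bounded has a subsequence converging weakly to an element of $\cI_k(\R^n)$ \cite[\S27]{Si}.
\item[(F2)] If $\omega\in\cR_k(\R^n)$ and $d\omega$ has locally finite mass, then $\omega\in\cI_k(\R^n)$ \cite[\S30]{Si}. Moreover, $\cR_k(\R^n)$ is closed under local convergence in mass.
\item[(F3)] If $\omega\in\cR_k(\R^N)$ and $n<N$, the components of $\omega$ with $I\subset\{1,\dots,n\}$ disintegrate as $\omega^s(dz)\,ds$, $s\in\R^{N-n}$. For a.e.\ $s$, $\omega^s\in\cR_k(\R^n)$, and its multiplicity agrees $|\omega^s|$-a.e.\ with that of $\omega$ \cite[4.3.2, 4.3.8]{Fe}.
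\item[(F4)] Let $k\ge1$, $\omega\in\cR_k(\R^n)$, $d\omega=0$. Let $(t,z)\mapsto h_t(z)$ be smooth and proper on $[a,b]\times\R^n$, each $h_t$ being a diffeomorphism. With a suitable sign, $\sigma=\pm h_\#([a,b]\times\omega)\in\cI_{k-1}(\R^n)$ satisfies $d\sigma=(h_b)_\#\omega-(h_a)_\#\omega$. For continuous $g\ge0$,
$$\int g\,d|\sigma|\le\int_a^b\!\!\int g(h_t)\,|(\partial_th_t)^\perp|\,J_t\,d|\omega|\,dt,$$
where $J_t$ is the tangential Jacobian of $h_t$ and $\perp$ is the component normal to the image \cite[\S\S26--27]{Si}.
\item[(F5)] Let $\omega\in\cR_k(\R^n)$. If $|\int\Tr(\Pi\,DF)\,d|\omega||\le\Lambda\int|F|\,d|\omega|$ for all $C^1$ vector fields $F$ compactly supported in $B(z,1)$, then $e^{\Lambda s}s^{k-n}|\omega|(B(z,s))$ is nondecreasing for $s\in(0,1)$ \cite[\S17]{Si}.
\end{itemize}

\subsection{Compactness of $BV$ functions}
A log-concave probability on $\R$ satisfies Cheeger's inequality. By the theorem of Bobkov and Houdr\'e \cite{BH}, there is then $c$, depending only on $\rho$, such that for every $p\in\N$
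\begin{equation}\label{cheeger}
\int_{\R^p}\Big|u-\int u\rho_p\,dz\Big|\rho_p\,dz\le c\int_{\R^p}\rho_p\,d|Du| .
\end{equation}
This is stated for locally Lipschitz $u\in L^1(\rho_p\,dz)$, and extends to locally $BV$ functions by the usual smooth approximation.

\begin{Lemma}\label{BVcomp}
Let $(G_j)$ be bounded in $L^1(X,\nu_0)$. Assume that there are finite numbers $\eps_n$, $n\ge0$, tending to $0$, such that
$$\Big|\int_XG_j\sum_{i=n+1}^N\partial_i^*g_i\,d\nu_0\Big|\le\eps_n$$
for all $j$, all $N>n$, and all $C^1_c$ functions $g_i$ of $(\xi_1,\dots,\xi_N)$ with $\sum_ig_i^2\le1$. Then $(G_j)$ is relatively compact in $L^1(X,\nu_0)$.
\end{Lemma}

\begin{proof}
Consider $E_NG_j$ as a function on $\R^N$. Its gradient in the last $N-n$ variables is a measure with $\rho_N$-weighted total variation at most $\eps_n$. We apply \eqref{cheeger} for fixed values of the first $n$ variables, integrate, and let $N\to\infty$. This gives $\|G_j-E_nG_j\|_{L^1}\le c\,\eps_n$.

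It remains to show that $u_j=E_nG_j$ is relatively compact for fixed $n$. We have $\int\rho_n\,d|D|u_j||\le\int\rho_n\,d|Du_j|\le\eps_0$. Let $b\in C^1_b(\R)$ satisfy $b(s)=\operatorname{sign}s$ for $|s|\ge1$. Testing $D_i|u_j|$ against $b(z_i)\rho_n(z)$ times a cutoff tending to $1$, we see that $\int|W'(z_i)||u_j|\rho_n\,dz$ is bounded in $j$. So the integrals of $|u_j|\rho_n$ outside large cubes are uniformly small. Inside the cubes we use the compact embedding of $BV$ in $L^1$.
\end{proof}

\section{Integral currents}

\subsection{Definitions and structure}
Let $\Lambda^k$ be the space of square summable families indexed by the sets $I\subset\N$ with $k$ elements. $\cM_k$ is the space of $\Lambda^k$-valued measures $S=(S_I)$, defined on the bounded Borel sets of $X$, whose total variation $|S|$ is finite on balls. For any weight $w$ we set $\M_w(S):=\int w\,d|S|$. The index is omitted for the weight of Hypothesis \ref{H1}.

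We denote by $\pi_nS$ the measure obtained by keeping only the components with $I\subset\{1,\dots,n\}$. For $J\subset\N$, $\iota_JS$ is obtained by keeping only those with $I\cap J\ne\emptyset$. Notice that $|\pi_nS|$ increases to $|S|$.

\begin{Definition}
Let $S\in\cM_k$ and $T\in\cM_{k+1}$. We write $T=dS$ if, for every $I$ with $k+1$ elements,
\begin{equation}\label{defd}
\int_X\varphi\,dT_I=-\sum_{i\in I}\eps(i,I)\int_X\partial_i^*\varphi\,dS_{I\setminus\{i\}},\qquad\varphi\in C^1_{bs}(X),
\end{equation}
where $\eps(i,I)=(-1)^{\#\{l\in I:\,l<i\}}$.
\end{Definition}

We identify a function $u$ with $u\nu_0\in\cM_0$. Then \eqref{defd} is the integration by parts formula that defines $BV$ functions in \cite{DPL}. If $w$ is $C^1$, the derivative of $u$ with respect to $\nu$ in the sense of that paper is the measure $w\,du$.

\begin{Definition}
$\cR_k(X)$ is the set of all $S\in\cM_k$ such that for each $n$ there is a Borel family of \emph{sections} $S^{n,y}\in\cR_k(\R^n)$, $y\in Y_n$, with $\rho_n|S^{n,y}|(dz)\eta_n(dy)$ finite on balls and
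\begin{equation}\label{sections}
\pi_nS(dz,dy)=\rho_n(z)\,S^{n,y}(dz)\,\eta_n(dy).
\end{equation}
$\cI_k(X)$ is the set of all $S\in\cR_k(X)$ for which $dS$ exists in $\cM_{k+1}$.
\end{Definition}

The sections are unique for a.e.\ $y$. The total variation of any group of components of $\pi_nS$ disintegrates as in \eqref{sections}. The next lemma is the boundary rectifiability theorem.

\begin{Lemma}\label{bdry}
Let $S\in\cR_k(X)$ and $T\in\cM_{k+1}$. Then $T=dS$ if and only if $T\in\cR_{k+1}(X)$ and $T^{n,y}=d(S^{n,y})$ for every $n$ and a.e.\ $y$. In this case $dT=0$.
\end{Lemma}

\begin{proof}
Since $\rho_n\partial_i^*\varphi=\partial_i(\rho_n\varphi)$ for $i\le n$, the condition is sufficient: integrate in $y$, with $n\ge\max I$.

Conversely, let $T=dS$. In \eqref{defd} take $I\subset\{1,\dots,n\}$ and $\varphi=f(z)g(y)$, with $f\in C^1_c(\R^n)$ and $g\in C^1_{bs}(Y_n)$. Both sides are integrals of $g$ against measures on $Y_n$, so the identity extends to bounded Borel $g$ with bounded support. The right hand side vanishes if $g=0$ $\eta_n$-a.e. Hence $\pi_nT$ does not charge $\R^n\times A$ when $\eta_n(A)=0$, and it disintegrates as $\rho_nT^{n,y}(dz)\eta_n(dy)$, with Radon measures $T^{n,y}$. Letting $f$ vary in a countable dense set we get $T^{n,y}=d(S^{n,y})$ for a.e.\ $y$, and (F2) gives $T^{n,y}\in\cR_{k+1}(\R^n)$. Finally, $dT=0$ because its sections satisfy $dT^{n,y}=0$.
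\end{proof}

The \emph{cylinder} over $\omega\in\cR_k(\R^N)$ is the measure $\rho_N(z)\omega(dz)\eta_N(dy)$, the other components being zero. It belongs to $\cR_k(X)$: its sections are $\omega\times\R^{n-N}$ for $n\ge N$, and are given by (F3) for $n<N$. If $\omega\in\cI_k(\R^N)$, Fubini's theorem in \eqref{defd} shows that the derivative of the cylinder is the cylinder over $d\omega$.

Let now $\nu_0$ be Gaussian, and let $\mathcal S^{n-k}$ be the spherical Hausdorff measure. By \cite{FP}, the Borel measures
$$\varrho_{k,n}(A):=\int_{Y_n}\int_{\{z:\,(z,y)\in A\}}\rho_n\,d\mathcal S^{n-k}\,\eta_n(dy),\qquad n\ge k,$$
increase with $n$. Their limit $\varrho_k$ is the Hausdorff--Gauss measure of codimension $k$ relative to our basis. The following representation extends the one of Hino \cite{Hi} for perimeters. It is not needed in the later proofs.

\begin{Proposition}\label{haus}
If $\nu_0$ is Gaussian and $S\in\cR_k(X)$, there are a Borel set $\Sigma$ and a Borel function $\theta:\Sigma\to\N$ such that $|S|=\theta\,\varrho_k$ on $\Sigma$ and $|S|(X\setminus\Sigma)=0$.
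\end{Proposition}

\begin{proof}
Write $S=\tau|S|$. Let $\theta_n(z,y)$ be the $(n-k)$-dimensional density of $|S^{n,y}|$ at $z$ if it exists and is a positive integer, and let $\theta_n=0$ otherwise. Hausdorff and spherical measures agree on rectifiable sets, so
$$|\pi_n\tau|\,|S|=|\pi_nS|=\theta_n\varrho_{k,n}.$$
By (F3), $\theta_{n+1}=\theta_n$ holds $|\pi_nS|$-a.e. Since $|\pi_n\tau|\uparrow1$ $|S|$-a.e., the increasing union $\Sigma$ of the sets
$$\Sigma_N:=\{\theta_n=\theta_N\ge1\text{ for all }n\ge N\}$$
carries $|S|$. Put $\theta=\lim_n\theta_n$ on $\Sigma$. For Borel $A\subset\Sigma_N$ and $n\ge N$ we have $\int_A\theta\,d\varrho_{k,n}=\int_A|\pi_n\tau|\,d|S|$. Let $n\to\infty$, and then $N\to\infty$.
\end{proof}

\subsection{A compactness theorem}
For each $m$ fix a countable set $\mathcal C_m\subset C^1_c(\R^m)$ such that every $f\in C^1_c(\R^m)$ is a $C^1$ limit of elements of $\mathcal C_m$ with supports in any given neighborhood of the support of $f$. For $S\in\cR_k(X)$ and $a=(m,I,f)$, with $I\subset\{1,\dots,m\}$ and $f\in\mathcal C_m$, we define the \emph{section function}
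$$S[a](x):=\int_{\R^m}f\rho_m\,dS^{m,y}_I,\qquad y=x-P_mx .$$
These functions determine $S$. Enumerating the triples as $a_1,a_2,\dots$, we obtain a distance
$$\cD(S,S'):=\sum_l2^{-l}\int_X\min\{1,|S[a_l]-S'[a_l]|\}\,d\nu_0 .$$

\begin{Theorem}\label{compact}
Let $S_j\in\cI_k(X)$, and assume that for every $q$
$$\sup_j\,(|S_j|+|dS_j|)(B_q)<\infty,\qquad\lim_{n\to\infty}\sup_j\,(|\iota_{(n,\infty)}S_j|+|\iota_{(n,\infty)}dS_j|)(B_q)=0 .$$
Then there is $S\in\cI_k(X)$ such that, along a subsequence, $\cD(S_j,S)\to0$ and $\cD(dS_j,dS)\to0$. Along this subsequence, $\M_w(S)\le\liminf_j\M_{w_j}(S_j)$ for any weights $w_j\to w$.
\end{Theorem}

\begin{proof}
\emph{First step: the section functions.} Fix $a=(m,I,f)$ and $\chi\in C^1_{bs}(Y_m)$. Let $B_q$ contain the support of $f\chi$. The functions $G_j:=\chi S_j[a]$ are bounded in $L^1(Y_m,\eta_m)$.

Let $N>n\ge m$ and $J=(n,N]$. Let $g_i$, $i\in J$, be $C^1_c$ functions of $(\xi_{m+1},\dots,\xi_N)$ with $\sum g_i^2\le1$. Formula \eqref{defd}, with index set $I\cup\{i\}$ and $\varphi=f\chi g_i$, gives
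\begin{align*}
\int G_j\,\partial_i^*g_i\,d\eta_m={}&-\int fg_i\,\partial_i\chi\,dS_{j,I}-(-1)^k\int f\chi g_i\,d(dS_j)_{I\cup\{i\}}\\
&-(-1)^k\sum_{l\in I}\eps(l,I)\int\chi g_i\,\partial_l^*f\,dS_{j,(I\cup\{i\})\setminus\{l\}} .
\end{align*}
We sum over $i\in J$ and use the Cauchy--Schwarz inequality. With $C$ depending only on $f$ and $\chi$, we obtain
$$\Big|\int G_j\sum_{i\in J}\partial_i^*g_i\,d\eta_m\Big|\le C\Big(\sup_{i>n}\lambda_i^{1/2}\,|S_j|+|\iota_JS_j|+|\iota_JdS_j|\Big)(B_q).$$
By Lemma \ref{BVcomp}, applied in $Y_m$, $(G_j)$ is relatively compact in $L^1$. The same holds with $dS_j$ in place of $S_j$, since $ddS_j=0$. We pass to a diagonal subsequence along which all section functions of $S_j$ and $dS_j$ converge a.e.\ and in $L^1$ on bounded sets.

\smallskip
\emph{Second step: the limit.} Fix $m$. By Fatou's lemma, for a.e.\ $y$ there is a further subsequence, depending on $y$, along which $|S_j^{m,y}|+|dS_j^{m,y}|$ is bounded on every compact set. By (F1) it has a limit point $S^{m,y}\in\cI_k(\R^m)$. Both $S^{m,y}$ and $dS^{m,y}$ are determined by the limits of the section functions. So they do not depend on the further subsequence, and they are measurable in $y$.

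Set $S^{(m)}:=\rho_mS^{m,y}(dz)\eta_m(dy)$.  Lower semicontinuity of the total variation on each section, followed by Fatou's lemma, gives
\begin{equation}\label{lsc}
|S^{(m)}|(B_q)\le\liminf_j|S_j|(B_{q+1}),\qquad \M_w(S^{(m)})\le\liminf_j\M_{w_j}(S_j).
\end{equation}
In the second inequality we used that $w_j(\cdot,y)\to w(\cdot,y)$ locally uniformly in $\R^m$.

Let $f\in C^1_c(\R^m)$, $f'\in C^1_c(\R)$, and let $g$ be bounded with bounded support in $Y_{m+1}$. By the first step, the integrals of $f(z)f'(z_{m+1})g(y)$ against $\pi_mS_j$ converge both to the integral against $S^{(m)}$ and to that against $\pi_mS^{(m+1)}$. Hence $\pi_mS^{(m+1)}=S^{(m)}$. By \eqref{lsc} and the lemma on vector measures in \cite[\S2.4]{DPL}, there is $S\in\cM_k$ with $\pi_mS=S^{(m)}$ for all $m$. So $S\in\cR_k(X)$.

In the same way the sections $dS^{m,y}$ define an element of $\cR_{k+1}(X)$, which is $dS$ by Lemma \ref{bdry}. Letting $m\to\infty$ in \eqref{lsc} ends the proof.
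\end{proof}

\begin{Remark}\em
Let $|S|_0$ be the total variation of the measure with components $\prod_{i\in I}\lambda_i^{-1/2}S_I$. This is the area computed with the norm of $X$; it corresponds to the space $BV_0$ of \cite{DPL}. We have $|S|\le C|S|_0$ and $|\iota_{(n,\infty)}S|\le C\sup_{i>n}\lambda_i^{1/2}|S|_0$. So Theorem \ref{compact} applies to every sequence with $|S_j|_0+|dS_j|_0$ bounded on balls, and the Federer--Fleming compactness theorem holds for this stronger notion of area.
\end{Remark}

\section{The Plateau problem}

For $S\in\cR_k(X)$ and $y\in Y_n$, let $S^{[n,y]}$ be the cylinder over $S^{n,y}$. It is obtained from $S$ by freezing the coordinates after the $n$-th. If $S\in\cI_k(X)$, then $d(S^{[n,y]})=(dS)^{[n,y]}$ for a.e.\ $y$, by Lemma \ref{bdry}.

Weights are frozen likewise: $w^{n,y}(x):=w(P_nx+y)$. If $w_j\to w$, $n_j\to\infty$ and $\|y_j\|\to0$, then $w_j^{n_j,y_j}\to w$.

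\begin{Lemma}\label{freeze}
Let $S\in\cR_k(X)$ and let $w$ be a weight.
\begin{itemize}
\item[(i)] For $l<n$ we have
$$\int\M_{w^{n,y}}(S^{[n,y]})\,d\eta_n\le\M_w(S),\qquad\int\M_{w^{n,y}}(\iota_{(l,\infty)}S^{[n,y]})\,d\eta_n\le\M_w(\iota_{(l,n]}S).$$
\item[(ii)] If $\cD(S_j,S)\to0$ and $n_j\to\infty$, then $\int\big(\cD(S_j^{[n_j,y]},S)+\|y\|\big)\,d\eta_{n_j}\to0$.
\item[(iii)] If $J_1,\dots,J_p\subset\N$ are disjoint, then $\sum_{l=1}^p\M_w(\iota_{J_l}S)\le\sqrt{kp}\;\M_w(S)$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{sections}, the two integrals in (i) equal $\M_w(\pi_nS)$ and $\M_w(\iota_{(l,n]}\pi_nS)$.

To prove (ii), let $a=(m,I,f)$ with $m\le n$. By the uniqueness of sections, $S_j^{[n,y]}[a](x)=S_j[a](P_nx+y)$ for a.e.\ $(x,y)$. The map $(x,y)\mapsto P_nx+y$ sends $\nu_0\otimes\eta_n$ to $\nu_0$, so $S_j[a](P_{n_j}x+y)-S[a](P_{n_j}x+y)\to0$ in measure. Also $G(P_nx+y)-G(x)\to0$ in measure for every measurable $G$, as one sees by approximating $G$ with cylindrical functions. Statement (ii) follows.

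For (iii), write $S=\tau|S|$. Each $I$ meets at most $k$ of the sets $J_l$. Therefore $\sum_l|\iota_{J_l}\tau|^2\le k$, and $\sum_l|\iota_{J_l}\tau|\le\sqrt{kp}$.
\end{proof}

\begin{Lemma}\label{select}
For each $j$ let $A_j,C_j,D_j$ be nonnegative random variables on some probability space. Assume that $\limsup\E A_j\le L<\infty$, $\sup\E C_j<\infty$ and $\E D_j\to0$. Then, along a subsequence, there are points $y_j$, outside any prescribed null sets, such that
$$\lim_jA_j(y_j)\le L,\qquad\sup_jC_j(y_j)<\infty,\qquad D_j(y_j)\to0 .$$
\end{Lemma}

\begin{proof}
The laws of $(A_j,C_j,D_j)$ are tight. Under a weak limit point, the first coordinate has mean at most $L$ and the third one vanishes. So the support of the limit contains a point $(\ell,c,0)$ with $\ell\le L$. Along the subsequence, each neighborhood of this point eventually has positive probability. Choose $y_j$ so that the three values converge to $(\ell,c,0)$.
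\end{proof}

The next theorem replaces compactness. The current $S$ that it produces need not be a limit point of the given sequence.

\begin{Theorem}\label{replace}
Let $w_j\to w$ be weights, let $S_j\in\cI_k(X)$ and $T\in\cR_{k+1}(X)$. Assume that
$$\cD(dS_j,T)\to0,\qquad\sup_j\M_{w_j}(dS_j)<\infty,\qquad L:=\liminf_j\M_{w_j}(S_j)<\infty .$$
Then there is $S\in\cI_k(X)$ with $dS=T$ and $\M_w(S)\le L$.
\end{Theorem}

\begin{proof}
\emph{First step: finding the gap.} We may assume that $\M_{w_j}(S_j)\to L$, and that the limits
$$b(n,N):=\lim_jb_j(n,N),\qquad b_j(n,N):=\M_{w_j}(\iota_{(n,N]}S_j)+\M_{w_j}(\iota_{(n,N]}dS_j),$$
exist for all $n<N$. The sequence $b(n):=\sup_Nb(n,N)$ is nonincreasing, and we claim that it tends to $0$. Otherwise there are $\eps>0$ and, for every $p$, disjoint blocks $(n,N]$, $p$ in number, each with $b(n,N)>\eps$. Lemma \ref{freeze}(iii) then gives $p\eps\le C\sqrt p$ with $C$ independent of $p$, which is false for large $p$.

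Choose $n_1<n_2<\cdots$ with $b(n_l)<4^{-l}$. For each $j$, the strict inequalities $b_i(n_l,n_j)<4^{-l}$, $l<j$, hold for all large $i$. After passing to a subsequence and relabelling, we therefore have
\begin{equation}\label{gap}
b_j(n_l,n_j)<4^{-l},\qquad l<j .
\end{equation}

\emph{Second step: freezing beyond the gap.} For $y\in Y_{n_j}$ write $S_j^y:=S_j^{[n_j,y]}$ and $w_j^y:=w_j^{n_j,y}$. On $(Y_{n_j},\eta_{n_j})$ define
\begin{align*}
A_j(y)&:=\M_{w_j^y}(S_j^y),\qquad D_j(y):=\cD(dS_j^y,T)+\|y\|,\\
C_j(y)&:=\M_{w_j^y}(dS_j^y)+\sum_{l<j}2^l\Big(\M_{w_j^y}(\iota_{(n_l,\infty)}S_j^y)+\M_{w_j^y}(\iota_{(n_l,\infty)}dS_j^y)\Big).
\end{align*}
By Lemma \ref{freeze}(i),(ii) and \eqref{gap}, Lemma \ref{select} applies. Let $y_j$ be the points that it provides, and put $S_j':=S_j^{y_j}\in\cI_k(X)$, $w_j':=w_j^{y_j}$. Then
$$w_j'\to w,\qquad\cD(dS_j',T)\to0,\qquad\lim_j\M_{w_j'}(S_j')\le L .$$
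The $w_j'$-masses of $dS_j'$ are bounded. Those of $\iota_{(n_l,\infty)}S_j'$ and $\iota_{(n_l,\infty)}dS_j'$ are at most $C2^{-l}$ for $l<j$, and they vanish for $l\ge j$. Since the $w_j'$ are uniformly bounded from below on balls, Theorem \ref{compact} applies to $(S_j')$. Its limit $S$ satisfies $dS=T$ and $\M_w(S)\le L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Plateau}]
Apply Theorem \ref{replace} to a minimizing sequence, with $w_j=w$ and $T=dS_0$.
\end{proof}

\section{The isoperimetric inequality}

\subsection{The finite dimensional case}
Let $1\le k\le n$. Let $e^{-V}$ be a probability density on $\R^n$ such that $V\in C^1$, $V(z)-|z|^2/2$ is convex, and $\nabla V$ has polynomial growth. A \emph{cycle} is an element $\omega\in\cR_k(\R^n)$ with $d\omega=0$. We set
\begin{align*}
\alpha(\omega)&:=(2\pi)^{k/2}\int e^{-V}d|\omega|,\\
\Fill(\omega)&:=\inf\Big\{(2\pi)^{(k-1)/2}\int e^{-V}d|\sigma|:\ \sigma\in\cR_{k-1}(\R^n),\ d\sigma=\omega\Big\}\in[0,\infty].
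\end{align*}
Define $\psi$ on $[0,1)$ by $\psi(0)=0$ and $\psi(e^{-r^2/2})=\Psi(r)$. It is continuous and increasing, and
\begin{equation}\label{psi}
\psi'(e^{-r^2/2})=\frac1{\sqrt{2\pi}\,r},\qquad r>0 .
\end{equation}

The following lower bound is proved in the Appendix.

\begin{Proposition}\label{entropy}
Let $\omega\in\cR_k(\R^n)$ with $0<\alpha(\omega)<\infty$, and let $\mu$ be the probability measure proportional to $e^{-V}|\omega|$. Assume that there is a bounded Borel vector field $h$ such that
\begin{equation}\label{var}
\int\Tr(\Pi\,DF)\,d\mu=\int\langle\nabla V-h,F\rangle\,d\mu,\qquad F\in C^1_c(\R^n;\R^n).
\end{equation}
Then
\begin{equation}\label{lsi}
\log\frac1{\alpha(\omega)}\le\frac12\int|h|^2d\mu .
\end{equation}
If equality holds, $\omega$ has multiplicity one and is carried by an affine subspace of codimension $k$.
\end{Proposition}

\begin{Theorem}\label{finite}
Every cycle $\omega_0$ with $\alpha(\omega_0)<1$ satisfies $\Fill(\omega_0)\le\psi(\alpha(\omega_0))$. If $\omega_0\ne0$ and equality holds, then $\omega_0$ is an oriented affine subspace with multiplicity one.
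\end{Theorem}

\begin{proof}
\emph{First step: almost minimal cycles.} Let $\kappa\in(0,1]$, and let $\omega$ be a cycle with $\alpha(\omega)=e^{-r^2/2}$, $r>0$. Assume that
\begin{equation}\label{almost}
\psi(\alpha(\omega'))\ge\psi(\alpha(\omega))-\kappa\Fill(\omega'-\omega)\quad\text{for all cycles $\omega'$ with }\alpha(\omega')<1 .
\end{equation}
We claim that $\kappa=1$ and that $\omega$ is an affine subspace with multiplicity one.

Let $\omega_t$ be the image of $\omega$ under the flow of a vector field $F\in C^\infty_c(\R^n;\R^n)$. By the first variation formula and by (F4), as $t\to0$,
\begin{align*}
\alpha(\omega_t)&=\alpha(\omega)\Big(1+t\int\big(\Tr(\Pi\,DF)-\langle\nabla V,F\rangle\big)d\mu\Big)+o(t),\\
\Fill(\omega_t-\omega)&\le\frac{\alpha(\omega)}{\sqrt{2\pi}}\,|t|\int|F|\,d\mu+o(t).
\end{align*}
We insert these in \eqref{almost}, with both signs of $t$, and use \eqref{psi}. We get
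$$\Big|\int\big(\Tr(\Pi\,DF)-\langle\nabla V,F\rangle\big)d\mu\Big|\le\kappa r\int|F|\,d\mu .$$
So \eqref{var} holds with $|h|\le\kappa r$, and \eqref{lsi} gives $r^2/2\le\kappa^2r^2/2$. Hence $\kappa=1$ and equality holds in \eqref{lsi}. The claim follows from Proposition \ref{entropy} and the constancy theorem \cite[\S26]{Si}.

\smallskip
\emph{Second step: the inequality.} Let $\mathcal Z$ be the set of cycles $\omega$ with $\alpha(\omega)\le\alpha(\omega_0)$ and $\Fill(\omega-\omega_0)<\infty$. We give it the distance $\Fill(\omega-\omega')$. Convergence in this distance implies convergence as distributions, so $\alpha$ is lower semicontinuous.

$\mathcal Z$ is complete. Indeed, a Cauchy sequence has a subsequence with $\omega_{j+1}-\omega_j=d\sigma_j$ and $\sum_j\int e^{-V}d|\sigma_j|<\infty$. By (F2), $\sum_j\sigma_j\in\cR_{k-1}(\R^n)$. The weak limit $\omega_1+d\sum_j\sigma_j$ of the subsequence has $\alpha\le\alpha(\omega_0)$, so it is a cycle by (F2), and it is the limit in $\mathcal Z$.

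Fix $\kappa<1$. Ekeland's principle \cite{Ek}, applied to $\psi\circ\alpha$, gives $\omega\in\mathcal Z$ such that
$$\psi(\alpha(\omega))+\kappa\Fill(\omega-\omega_0)\le\psi(\alpha(\omega_0))$$
and such that the inequality in \eqref{almost} holds for $\omega'\in\mathcal Z$. For $\omega'\notin\mathcal Z$ that inequality is trivial. By the first step $\omega=0$. Thus $\kappa\Fill(\omega_0)\le\psi(\alpha(\omega_0))$, and we let $\kappa\to1$.

\smallskip
\emph{Third step: equality.} If equality holds for $\omega_0$, then for every cycle $\omega'$ with $\alpha(\omega')<1$
$$\psi(\alpha(\omega'))\ge\Fill(\omega')\ge\psi(\alpha(\omega_0))-\Fill(\omega'-\omega_0).$$
So the first step applies to $\omega_0$ with $\kappa=1$.
\end{proof}

For the standard Gaussian density $\gamma_n$, cycles of any size can be filled.

\begin{Proposition}\label{cone}
If $\omega$ is a cycle and $\int\gamma_n\,d|\omega|<\infty$, there is $\sigma\in\cI_{k-1}(\R^n)$ with $d\sigma=\omega$ and $\int\gamma_n\,d|\sigma|\le\sqrt{\pi/2}\int\gamma_n\,d|\omega|$.
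\end{Proposition}

\begin{proof}
For $v\in\R^n$ and $t\in[0,\pi/2)$ set
$$h_t(z):=\frac{z-v\sin t}{\cos t},\qquad v':=\frac{v-z\sin t}{\cos t}.$$
The map $h_t$ preserves tangent directions, $J_t=\cos^{k-n}t$, and $\partial_th_t=-v'/\cos t$. For fixed $z$ and $t$,
$$\gamma_n(h_t(z))\,\gamma_n(v)\,dv=\gamma_n(z)\,\gamma_n(v')\cos^nt\,dv' .$$
Let $v$ have law $\gamma_n$. The mean of $\int\gamma_n\,d|(h_t)_\#\omega|$ is then $\cos^kt\int\gamma_n\,d|\omega|$. So, along a sequence $t_j\to\pi/2$, this mass tends to $0$ for a.e.\ $v$. The mean of
$$L(v):=\int_0^{\pi/2}\!\!\int\gamma_n(h_t)\,|\Pi^\perp\partial_th_t|\,J_t\,d|\omega|\,dt$$
is
$$\int_{\R^k}|u|\gamma_k(u)\,du\int_0^{\pi/2}\cos^{k-1}t\,dt\int\gamma_n\,d|\omega|=\sqrt{\frac\pi2}\int\gamma_n\,d|\omega|,$$
since the first two factors are $\sqrt2\,\Gamma(\frac{k+1}2)/\Gamma(\frac k2)$ and $\sqrt\pi\,\Gamma(\frac k2)/(2\Gamma(\frac{k+1}2))$.

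Choose $v$ with $L(v)$ at most its mean and with $(h_{t_j})_\#\omega\to0$. The currents given by (F4) on $[0,t_j]$ converge in weighted mass to some $-\sigma\in\cR_{k-1}(\R^n)$. We have $d\sigma=\omega$ and $\int\gamma_n\,d|\sigma|\le L(v)$.
\end{proof}

\subsection{Proof of Theorem \ref{Iso}}
By Lemmas \ref{freeze} and \ref{select}, along a subsequence there are $y_n\in Y_n$ such that $\omega_n:=T^{n,y_n}$ is a cycle and, with $T_n:=T^{[n,y_n]}$ and $w_n:=w^{n,y_n}$,
$$\|y_n\|\to0,\qquad\cD(T_n,T)\to0,\qquad\lim_n\M_{w_n}(T_n)\le\M(T).$$
Then $w_n\to w$. Since $w$ is bounded, $c_n:=\int w_n\,d\gamma\to1$.

For (a), consider the probability density $e^{-V(z)}:=w(z,y_n)\gamma_n(z)/c_n$ on $\R^n$. By Hypothesis \ref{H2} it satisfies the assumptions of Section 5.1. We have
$$\lim_n\alpha(\omega_n)=\lim_n\,(2\pi)^{k/2}c_n^{-1}\M_{w_n}(T_n)\le e^{-r^2/2}<1 .$$
For large $n$, Theorem \ref{finite} gives $\sigma_n\in\cI_{k-1}(\R^n)$ with $d\sigma_n=\omega_n$, whose cylinder $S_n$ satisfies
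$$dS_n=T_n,\qquad\M_{w_n}(S_n)\le c_n(2\pi)^{-(k-1)/2}\psi(\alpha(\omega_n))+1/n .$$
The lower limit of the right hand side is at most $(2\pi)^{-(k-1)/2}\Psi(r)$. Theorem \ref{replace} yields $S$.

The proof of (b) is the same, with $w_n=1$ and Proposition \ref{cone} in place of Theorem \ref{finite}. Optimality is shown in Section \ref{gauss}. \qed

\section{Examples}

\subsection{Gaussian measures}\label{gauss}
Let $\nu=\gamma$ be a centered nondegenerate Gaussian measure with covariance $Q$, and let $Qe_i=\lambda_ie_i$. Then $R=Q^{1/2}$ and both hypotheses hold. By Theorems \ref{Plateau} and \ref{Iso}(b), \emph{every} $T\in\cI_k(X)$, $k\ge1$, with $dT=0$ and finite mass bounds an integral current of least mass.

For $a\in\R^k$ with $|a|=r\ge0$, let $T_a$ be the cylinder over the Dirac mass at $a$. This is the flat $\{\xi_1=a_1,\dots,\xi_k=a_k\}$, and $\M(T_a)=(2\pi)^{-k/2}e^{-r^2/2}$. Let $S\in\cI_{k-1}(X)$ satisfy $dS=T_a$. By Lemma \ref{bdry}, for a.e.\ $y\in Y_k$,
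$$|u(a)|\le\int|\nabla u|\,d|S^{k,y}|,\qquad u\in C^1_c(\R^k).$$
Take radial functions $u$ with $|\nabla u|\le\gamma_k$ that approach $\int_{|z|}^\infty(2\pi)^{-k/2}e^{-s^2/2}ds$, and integrate in $y$. We get
$$\M(S)\ge(2\pi)^{-(k-1)/2}\Psi(r).$$
The cylinder over a half-line from $a$ pointing away from the origin attains this value. So Theorem \ref{Iso}(a) is optimal for every $r>0$. For $r=0$ the ratio $\M(S)/\M(T_a)$ is at least $\sqrt{\pi/2}$, and (b) is optimal too.

For $k=1$ and $T=d\one_E$, the fillings of $T$ are the functions $\one_E+c$ with integer $c$. Their least mass is $\min\{\gamma(E),1-\gamma(E)\}$, and (a) is the classical Gaussian isoperimetric inequality.

\subsection{Invariant measures of reaction--diffusion equations}
As in \cite[\S5.1]{DPL}, consider
$$dX(t)=[AX(t)-f(X(t))]\,dt+dW(t),$$
where $A$ is the Dirichlet Laplacian on $(0,1)$, $f=\Phi'$ is an increasing polynomial of degree $p>1$, and $W(t)$ is a cylindrical Wiener process in $L^2(0,1)$. The invariant measure is $\nu=e^{-2U}\gamma$. Here $\gamma$ has covariance $(-2A)^{-1}$ in $L^2(0,1)$, and $U(x)=\int_0^1\Phi(x(s))\,ds+\text{const}$.

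Take $X=D((-A)^{\beta/2})$ with $\frac12-\frac1{p+1}<\beta<\frac12$. Then $\gamma$ is concentrated on $X$, and $X$ is embedded in $L^{p+1}(0,1)$. So $U$ is convex, bounded from below and $C^1$ on $X$, with gradient of polynomial growth. Both hypotheses hold, and Theorems \ref{Plateau} and \ref{Iso}(a) apply to $\nu$. The coordinates $\xi_i$, and hence the areas, do not depend on $\beta$.

\subsection{Non Gaussian product measures}
The measures of \cite[\S5.2]{DPL} correspond to $w=1$ and $W(s)=|s|^{2m}/2m+\text{const}$, $m\ge1$, up to a constant factor in $R$. They satisfy Hypothesis \ref{H1}, so Theorem \ref{Plateau} applies to them.

\subsection{Level sets}
Let $g\in C^1(X;\R^k)$, and assume that $\tau_g:=R\nabla g_1\wedge\dots\wedge R\nabla g_k$ is $\nu$-integrable. Slicing $\R^n$ by the maps $g(\cdot,y)$ \cite[4.3.2]{Fe} and integrating in $y$, we obtain measures $T_c^{(n)}$, $c\in\R^k$. Their sections are cycles carried by $\{g=c\}$, and
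$$\int\chi(c)\,T_c^{(n)}dc=\chi(g)\,\pi_n\tau_g\,\nu_0\quad(\chi\in C_c(\R^k)),\qquad\int\M(T_c^{(n)})\,dc=\int|\pi_n\tau_g|\,d\nu .$$
The first identity gives $\pi_nT_c^{(n+1)}=T_c^{(n)}$ for a.e.\ $c$, and the second one gives $\sup_n\M(T_c^{(n)})<\infty$ for a.e.\ $c$. Hence almost every level set of $g$ carries a current $T_c\in\cI_k(X)$ with $dT_c=0$, and
$$\int_{\R^k}\M(T_c)\,dc=\int_X|\tau_g|\,d\nu .$$
These currents are in general not cylindrical.

\appendix
\section{Proof of Proposition \ref{entropy}}

Write $\alpha=\alpha(\omega)$ and $p=n-k$, so that $\mu=(2\pi)^{k/2}\alpha^{-1}e^{-V}|\omega|$. Let $\zeta$ have law $\mu$, and let $Z$ be an independent standard Gaussian vector in $\R^n$. Below, $\Pi$, $\Pi^\perp$, $h$ and the multiplicity $\theta$ are evaluated at $\zeta$. For $\eps\in(0,1)$ let $f_\eps$ be the density of $\zeta_\eps:=\zeta+\eps Z$; it is smooth, positive and bounded. We estimate $\E\log(\eps^kf_\eps(\zeta_\eps))$ from both sides.

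\smallskip
\emph{First step: moments.} By convexity, $\langle\nabla V(z)-h(z),z\rangle\ge|z|^2-C|z|$. In \eqref{var} take $F(z)=\chi(z/q)(1+|z|^2)^lz$, where $\chi$ is a cutoff, and let $q\to\infty$. By induction on $l=0,1,\dots$, all moments of $\zeta$ are finite. The case $l=0$ then gives
\begin{equation}\label{trace}
\E\langle\nabla V(\zeta)-h,\zeta\rangle=p .
\end{equation}

\emph{Second step: the lower bound.} We have
$$\eps^kf_\eps(z+\eps v)=(2\pi)^{-n/2}\eps^{-p}\int\exp\Big(-\frac12\Big|v-\frac{z'-z}\eps\Big|^2\Big)\,\mu(dz').$$
At $\mu$-a.e.\ $z$ the blow-ups of $|\omega|$ converge to $\theta(z)\mathcal H^p$ on the tangent space. Therefore
\begin{equation}\label{blow}
\liminf_{\eps\to0}\eps^kf_\eps(z+\eps v)\ge\frac{\theta(z)}\alpha\,e^{-V(z)}\,e^{-|\Pi^\perp(z)v|^2/2}.
\end{equation}
Replacing $F$ by $e^VF$ in \eqref{var}, we get $\int\Tr(\Pi\,DF)\,d|\omega|=\int\langle\Pi^\perp\nabla V-h,F\rangle\,d|\omega|$. So (F5) applies at each $z$, with $\Lambda$ bounded by a polynomial in $|z|$. Since $\theta\ge1$, there are $C$ and $N$ independent of $\eps$ such that
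$$\mu(B(z,\eps))\ge\eps^p\exp(-C(1+|z|^N))\quad\text{for $\mu$-a.e.\ }z .$$
Hence $\log(\eps^kf_\eps(\zeta_\eps))\ge-C'(1+|\zeta|^N+|Z|^2)$. By Fatou's lemma and \eqref{blow},
\begin{equation}\label{lower}
\liminf_{\eps\to0}\E\log(\eps^kf_\eps(\zeta_\eps))\ge\log\frac1\alpha+\E\log\theta-\E V(\zeta)-\frac k2 .
\end{equation}

\emph{Third step: the upper bound.} By the theorems of Brenier and McCann \cite[Thms.\ 2.12, 4.8]{Vi}, there is a convex function $\phi=\phi_\eps$ on $\R^n$ such that $\nabla\phi(\zeta_\eps)$ has density $e^{-V}$ and
\begin{equation}\label{MA}
f_\eps=e^{-V(\nabla\phi)}\det D^2\phi\quad\text{a.e.}
\end{equation}
Here $D^2\phi$ is the absolutely continuous part of the Hessian. Set
$$A:=\Pi+\eps\Pi^\perp,\qquad\Xi:=\Pi^\perp Z-h,\qquad\Theta_\eps:=\nabla\phi(\zeta_\eps)-\zeta .$$
Then $\det A=\eps^k$ and $\E|\Xi|^2=k+\E|h|^2$.

Let $F\in C^1_c(\R^n;\R^n)$. We use \eqref{var} for fixed $Z$, and Gaussian integration by parts for fixed $\zeta$. They give, respectively,
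$$\E\Tr(\Pi\,DF(\zeta_\eps))=\E\langle F(\zeta_\eps),\nabla V(\zeta)-h\rangle,\qquad\eps\,\E\Tr(\Pi^\perp DF(\zeta_\eps))=\E\langle F(\zeta_\eps),\Pi^\perp Z\rangle .$$
We add these identities and take $F=\chi(\cdot/q)\nabla\phi^s$, where $\phi^s$ is a mollification of $\phi$ and $0\le\chi\le1$. As $s\to0$, $\nabla\phi^s\to\nabla\phi$ a.e.\ and locally boundedly, while $0\le D^2\phi^s\to D^2\phi$ a.e. So Fatou's lemma applies to the term containing $D^2\phi^s$. We then let $q\to\infty$, using $\nabla\phi(\zeta_\eps)\in L^2$. Together with \eqref{trace} and $\E\langle\zeta,\Pi^\perp Z\rangle=0$, this yields
\begin{equation}\label{ibp}
\E\Tr(A\,D^2\phi(\zeta_\eps))\le\E\langle\zeta+\Theta_\eps,\nabla V(\zeta)+\Xi\rangle=p+\E\langle\Theta_\eps,\nabla V(\zeta)+\Xi\rangle .
\end{equation}
The inequality $\log t\le t-1$, applied to the eigenvalues of $A^{1/2}D^2\phi A^{1/2}$, and the convexity of $V-|\cdot|^2/2$ give
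\begin{align*}
\log(\eps^k\det D^2\phi(\zeta_\eps))&\le\Tr(A\,D^2\phi(\zeta_\eps))-n,\\
-V(\nabla\phi(\zeta_\eps))&\le-V(\zeta)-\langle\nabla V(\zeta),\Theta_\eps\rangle-\tfrac12|\Theta_\eps|^2 .
\end{align*}
We add these inequalities, take expectations, and use \eqref{MA} and \eqref{ibp}:
\begin{align}\label{upper}
\E\log(\eps^kf_\eps(\zeta_\eps))&\le-\E V(\zeta)-k+\E\big(\langle\Theta_\eps,\Xi\rangle-\tfrac12|\Theta_\eps|^2\big)\notag\\
&=-\E V(\zeta)-\frac k2+\frac12\E|h|^2-\frac12\E|\Theta_\eps-\Xi|^2 .
\end{align}

\emph{Fourth step: conclusion.} By \eqref{lower} and \eqref{upper},
$$\log\frac1\alpha+\E\log\theta+\frac12\limsup_{\eps\to0}\E|\Theta_\eps-\Xi|^2\le\frac12\E|h|^2 .$$
Since $\theta\ge1$, this proves \eqref{lsi}.

If equality holds in \eqref{lsi}, then $\theta=1$ a.s.\ and $\nabla\phi_\eps(\zeta_\eps)\to\zeta+\Xi$ in $L^2$. Let $(\zeta',\Xi')$ come from an independent copy of $(\zeta,Z)$. The maps $\nabla\phi_\eps$ are monotone, so in the limit
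$$\langle\zeta+\Xi-\zeta'-\Xi',\zeta-\zeta'\rangle\ge0\quad\text{a.s.}$$
Given $(\zeta,\zeta')$, the left hand side is a Gaussian variable with variance
$$|\Pi^\perp(\zeta)(\zeta-\zeta')|^2+|\Pi^\perp(\zeta')(\zeta-\zeta')|^2 .$$
A nonnegative Gaussian variable has variance zero. Hence, for $\mu$-a.e.\ $z$, the measure $\mu$ is carried by the affine subspace $z+\Pi(z)\R^n$. \qed

\end{document}
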